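\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nor}{Nor}

\begin{document}

\title[The Northcott property and finite local degrees]
{The Northcott property for abelian extensions with finite local degrees
and for anticyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

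\begin{abstract}
We prove that every abelian extension of a number field with finite local
degrees has the Northcott property. Bombieri and Zannier proved this when the
local degrees are uniformly bounded, and Checcoli and Fehm showed that it fails
for general Galois extensions. We deduce it from a stronger fact: the
Bombieri--Zannier lower bound for heights in totally $p$-adic fields persists,
up to an absolute constant, in every finite extension, whatever its degree and
ramification. The same method shows that anticyclotomic $\Z_p$-extensions have
the Northcott property. These appear to be the first infinite extensions with
this property in which only finitely many primes ramify.
\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be the absolute logarithmic Weil height. The \emph{Northcott number} of
a field $L\subseteq\Qb$ is
\[
 \Nor(L)=\inf\{T:\ h(\alpha)\le T\text{ for infinitely many }\alpha\in L\},
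 \qquad \inf\emptyset=\infty .
\]
Following Bombieri and Zannier \cite{BZ}, we say that $L$ has the
\emph{Northcott property} (N) if $\Nor(L)=\infty$.

Throughout, $K$ is a number field. A Galois extension $F/K$ has \emph{finite
local degree} at a prime $\p$ of $K$ if the decomposition groups above $\p$ are
finite. In that case let $e_\p$ be the ramification index of $F/K$ at $\p$, and
let $q_\p$ be the cardinality of the residue field of $F$ at a place above
$\p$. Put
\begin{equation}\label{eq:S}
 \lambda_\p=\frac{\log N\p}{[K:\Q]\,e_\p},\qquad
 \Sf(F/K)=\sum_\p\frac{\lambda_\p}{q_\p+1},
\end{equation}
where the sum is over the primes at which $F$ has finite local degree. We say
that $F$ has \emph{finite local degrees} if these are all the primes.

\subsection{What was known}
There are three main sources of infinite extensions with (N).
\begin{enumerate}[(1)]
\item Abelian extensions of $K$ with \emph{uniformly bounded} local degrees,
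that is, of finite exponent, have (N) \cite[Theorem 1]{BZ}.
\item If $F/\Q$ is Galois, then $\Nor(F)\ge\frac12\Sf(F/\Q)$
\cite[Theorem 2]{BZ}; see \cite{FM,DK} for generalisations. Checcoli and Fehm
\cite{CF} showed that the sum can diverge for infinite extensions.
\item The union of a tower of number fields has (N) if the relative
discriminants grow quickly enough (Widmer \cite{W1,W2}).
\end{enumerate}
Property (N) also passes to subfields and, by Dvornicich and Zannier
\cite[Theorem 2.1]{DZ}, to finite extensions.

Bombieri and Zannier asked whether uniformly bounded local degrees always imply
(N). Checcoli and Fehm \cite{CF} studied the relation between (N) and local
degrees, and showed that finite local degrees do not suffice in general. They
observed that (2) does not contain (1), since $\Sf$ converges for the
compositum of all quadratic fields. They also asked whether divergence of $\Sf$
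is preserved by finite extensions. Jenvrin \cite{Je} showed that it is not.

\subsection{New results}
Our first theorem removes the uniform bound from (1).

\begin{mainthm}\label{thm:A}
Every abelian extension of a number field with finite local degrees has the
Northcott property. More precisely, let $L/K$ be any abelian extension, and let
$S$ be the set of primes at which it has finite local degree. Then
\[
 \Nor(L)\ \ge\ \frac{3}{100\,[K:\Q]}\sum_{\p\in S}\frac{\log N\p}{N\p+1}.
\]
\end{mainthm}

Neither the inertia degrees nor the ramification indices appear in this bound.
Every prime of finite local degree counts as if it split completely. The reason
is the next theorem, which has no commutativity hypothesis.

\begin{mainthm}\label{thm:B}
Let $F/K$ be a Galois extension and let $L/F$ be any finite extension. Then
\[
 \Nor(L)\ \ge\ \tfrac{3}{100}\,\Sf(F/K).
\]
Moreover, for $0<\varepsilon<\frac12$ we have
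$\Nor(L)\ge(\frac12-\varepsilon)\Sf(F/K)-C(\varepsilon)$, where
$C(\varepsilon)$ depends only on $\varepsilon$.
\end{mainthm}

So although the sum $\Sf$ is not stable under finite extensions, the height
bound that it gives is stable up to an absolute constant. The constant tends to
that of Bombieri and Zannier as the sum grows. The bounds available before
deteriorate with $L$. One is (2), applied to the Galois closure of $L$. The
other is $\Nor(L)\ge\Nor(F)/[L:F]-\log2$, which comes from the coefficients of
minimal polynomials over $F$.

Theorem \ref{thm:B} is sharp up to the constant. Let $S$ be a finite set of
prime numbers, and let $F$ be the maximal extension of $\Q$ in which they all
split completely. Together with the upper bound of \cite[Example 2]{BZ}, the
theorem gives
\[
 \frac3{100}\sum_{p\in S}\frac{\log p}{p+1}\ \le\ \Nor(L)\ \le\
 \sum_{p\in S}\frac{\log p}{p-1}
\]
for \emph{every} finite extension $L/F$. The archimedean analogue is false:
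adjoining $\sqrt{-1}$ to the field of totally real numbers gives a field that
contains all roots of unity.

The method also applies to some extensions with infinite local degrees.

\begin{mainthm}\label{thm:C}
\begin{enumerate}[(a)]
\item Let $K$ be imaginary quadratic. For each prime number $\ell$ let
$k_\ell\in\{0,1,2,\dots,\infty\}$, with $k_\ell=\infty$ for only finitely many
$\ell$. Then the compositum of the ring class fields of $K$ of conductor
dividing $\prod_\ell\ell^{k_\ell}$ has the Northcott property. In particular,
so does the anticyclotomic $\Z_p$-extension of $K$, for every $p$.
\item Let $K$ be a number field with $r_2\ge1$ complex places. For every prime
number $p$, there is a $\Z_p^{r_2}$-extension of $K$ with the Northcott
property.
\end{enumerate}
\end{mainthm}

To my knowledge, no infinite extension ramified at only finitely many primes
was known to have (N). The cyclotomic $\Z_p$-extension never has (N), because a
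finite extension of it contains infinitely many roots of unity.

This paper does not settle the question of Bombieri and Zannier for non-abelian
extensions, whose main case is the compositum $\Q^{(d)}$ of all number fields
of degree at most $d$. A positive answer for that field was announced in the
preprint \cite{Pre}, but the later paper \cite{MTWY}, which proves partial
results, treats even $d=3$ as open. We use neither paper. Our theorems concern
fields whose local degrees need not be uniformly bounded.

\subsection{The method}
Suppose that $L/F$ is finite and Galois, and that $L$ has infinitely many
elements $\alpha$ of height at most $T$. The tuples of conjugates of these
elements over $F$ are Zariski dense in some subvariety $Z$ of a power of
$\PP^1$. We have no control over the dimension or the degree of $Z$, and the
argument is arranged so that both cancel.

We study interpolation determinants of polynomials on $Z$ as functions of the
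multidegree. At each finite place, minus the logarithm of the largest
determinant is convex in each partial degree. The congruence
$\alpha^q\equiv\sigma\alpha$ makes this convexity strict. Indeed,
multiplication by the $q$-th power of a coordinate enlarges a space of
polynomials $q$ times as much as multiplication by the coordinate does. At a
well-chosen multidegree, multiplication by a conjugate coordinate enlarges it
by less. The congruence therefore forces a drop in rank modulo the prime.
Finally, we perturb the partial degrees by independent random variables of mean
zero. This preserves the expected dimension, while the gains from convexity add
up.

The use of the Frobenius congruence to bound heights goes back to Dobrowolski
\cite{Do} and, for abelian extensions, to Amoroso and Dvornicich \cite{AD}. Our
determinants are finite versions of those that define transfinite diameters and
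sectional capacities \cite{RLV}.

\section{The main inequality and its consequences}

Let $K\subseteq F\subseteq L$, with $F/K$ and $L/K$ Galois. The quantities
$q_\p$ and $\lambda_\p$ always refer to $F/K$, as in \eqref{eq:S}. Suppose that
$F$ has finite local degree at $\p$, and let $v$ be a place of $L$ above $\p$.
A \emph{Frobenius element} at $v$ is an element of $\Gal(L/F)$ that fixes $v$
and induces $y\mapsto y^{q_\p}$ on the residue field. These elements form a
coset of the inertia group of $L/F$ at $v$. Let $C_\p$ be the set of all
Frobenius elements at all places above $\p$. Write $y^+=\max(y,0)$.

\begin{theorem}\label{thm:main}
Let $A$ be a finite non-empty subset of $\Gal(L/K)$. For $a\in A$, let $S_a$ be
the set of primes $\p$ at which $F$ has finite local degree and for which
$C_\p a\subseteq A$. Let $\theta>0$ and
$\kappa=(e^{2\theta}-1-\theta)/\theta$. Then
\[
 \Nor(L)\ \ge\ \frac{\theta}{2(1+\theta)}\ \min_{a\in A}\
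 \sum_{\p\in S_a}\lambda_\p\,\frac{(q_\p-\kappa)^+}{q_\p^2}.
\]
\end{theorem}

We prove this in Sections \ref{sec:local}--\ref{sec:proof}. For $\theta=1/4$ we
have $\kappa=4\sqrt e-5<8/5$. For $q\ge2$ we have
\[
 (q-\tfrac85)(q+1)-\tfrac3{10}q^2=\tfrac1{10}(q-2)(7q+8)\ge0 .
\]
So the theorem gives
\begin{equation}\label{eq:simple}
 \Nor(L)\ \ge\ \frac3{100}\ \min_{a\in A}\
 \sum_{\p\in S_a}\frac{\lambda_\p}{q_\p+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Write $L=F(\beta)$ and adjoin the conjugates of $\beta$ over $K$. This does not
increase $\Nor(L)$, so we may assume that $L/K$ is Galois. Take $A=\Gal(L/F)$.
Each $S_a$ then consists of all the primes at which $F$ has finite local
degree, and \eqref{eq:simple} is the first assertion.

For the second, choose $\theta$ with $\theta/(1+\theta)\ge1-\varepsilon$. Then
choose $q_0$ such that $(q-\kappa)/q^2\ge(1-\varepsilon)/(q+1)$ for $q\ge q_0$.
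Since $\sum_{\p\mid p}\lambda_\p\le\log p$, the primes with $q_\p<q_0$
contribute at most $\sum_{p<q_0}\log p$ to $\Sf(F/K)$. Now apply Theorem
\ref{thm:main}, and use $\frac12(1-\varepsilon)^2\ge\frac12-\varepsilon$.
\end{proof}

Theorem \ref{thm:A} is a special case of the following statement on central
extensions. It is a counterpart for (N) of the theorem of Amoroso, David and
Zannier \cite{ADZ} on the Bogomolov property.

\begin{cor}\label{cor:central}
Let $L/K$ be Galois, and let $F$ be the fixed field of a closed central
subgroup of $\Gal(L/K)$. Let $S$ be the set of primes at which $L$ has finite
local degree. Then
\[
 \Nor(L)\ge\frac3{100}\sum_{\p\in S}\frac{\lambda_\p}{q_\p+1},
\]
where $\lambda_\p$ and $q_\p$ refer to $F/K$.
\end{cor}

\begin{proof}
Let $S'\subseteq S$ be finite. For $\p\in S'$, the decomposition groups of
$L/F$ at the places above $\p$ are finite, central and conjugate in
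$\Gal(L/K)$. So they coincide. As $\p$ runs over $S'$, they generate a finite
central subgroup $\Gamma$. The field $L^\Gamma$ is Galois over $K$, and the
places of $F$ above $S'$ split completely in it. Hence
$\Sf(L^\Gamma/K)\ge\sum_{\p\in S'}\lambda_\p/(q_\p+1)$. Apply Theorem
\ref{thm:B} to $L/L^\Gamma$, and let $S'$ exhaust $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $F=K$ in Corollary \ref{cor:central}. The sum of $\log N\p/(N\p+1)$ over
all primes of $K$ diverges.
\end{proof}

For Theorem \ref{thm:C} we use sets $A$ that are not groups. Let $L/K$ be
abelian. Call an ideal $\mathfrak a=\p_1\cdots\p_k$ of $\OO_K$, with $k\ge1$,
\emph{torsion for $L$} if each $\p_j$ has finite inertia group in $\Gal(L/K)$
and $\sigma_1\cdots\sigma_k$ has finite order. Here $\sigma_j$ is a Frobenius
element of $L/K$ above $\p_j$, and its choice does not matter.

\begin{cor}\label{cor:cycles}
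Let $L/K$ be abelian, and let $\mathfrak a_1,\mathfrak a_2,\dots$ be pairwise
coprime ideals that are torsion for $L$. Then
\[
 \Nor(L)\ge\frac{3}{100\,[K:\Q]}\sum_i\ \min_{\p\mid\mathfrak a_i}
 \frac{\log N\p}{N\p+1}.
\]
In particular, $L$ has \textup{(N)} if $\ell\OO_K$ is torsion for $L$ for all
but finitely many prime numbers $\ell$.
\end{cor}

\begin{proof}
It suffices to treat finitely many ideals
$\mathfrak a_i=\p_{i,1}\cdots\p_{i,k_i}$. Take $F=K$, and choose
$\sigma_{i,j}\in C_{\p_{i,j}}$. Let $\Gamma$ be the finite group generated by
the inertia groups of the $\p_{i,j}$ and by the products
$\sigma_{i,1}\cdots\sigma_{i,k_i}$. Let $A$ be the set of elements
\[
 a=\gamma\prod_i(\sigma_{i,1}\cdots\sigma_{i,j_i}),\qquad
 \gamma\in\Gamma,\quad 0\le j_i<k_i .
\]
For such an $a$, the set $S_a$ contains $\p_{i,j_i+1}$ for every $i$. These
primes are distinct, so the inequality follows from \eqref{eq:simple}.

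For the last assertion, use the ideals $\ell\OO_K$ with $\ell$ large and
completely split in $K$. By Chebotarev's theorem, the sum of
$\log\ell/(\ell+1)$ over these $\ell$ diverges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(a) Let $L$ be the compositum, and let $K[c]$ be the ring class field of
conductor $c$; see \cite[\S\S7, 9]{Cox}. Let $k_\ell<\infty$. Let
$L'\subseteq L$ be the union of the $K[c]$ with $c$ dividing
$\prod_{\ell'\ne\ell}\ell'^{\,k_{\ell'}}$. The class number formula for orders
gives $[K[c\ell^{k_\ell}]:K[c]]\le2\ell^{k_\ell}$, so $L/L'$ is finite. By the
definition of ring class fields, the primes above $\ell$ are unramified in
$L'/K$ and $\ell\OO_K$ has trivial Artin symbol there. So $\ell\OO_K$ is
torsion for $L$, and Corollary \ref{cor:cycles} applies. The anticyclotomic
$\Z_p$-extension lies in $\bigcup_kK[p^k]$.

(b) The compositum of all $\Z_p$-extensions of $K$ is unramified outside $p$,
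and has Galois group $\Z_p^d$ with $d\ge r_2+1$
\cite[Proposition 13.2 and Theorem 13.4]{Wa}. By the reciprocity law, for
$\ell\ne p$ the Artin symbol of $\ell\OO_K$ lies in the image of
$\Z_p^\times\subseteq\prod_{\p\mid p}\OO_{K_\p}^\times$. This image is a
$\Z_p$-submodule of rank at most one, so it vanishes in some quotient
isomorphic to $\Z_p^{r_2}$. Corollary \ref{cor:cycles} applies to the
corresponding field.
\end{proof}

\section{A local lemma}\label{sec:local}

This section turns the Frobenius congruence into divisibility of minors. It
allows arbitrary ramification.

Let $k\subseteq E\subseteq E_1$ be finite extensions of $\Q_p$, with $E/k$
Galois. Let $\varpi$ be a uniformiser of $k$, and let $q$ be the cardinality of
its residue field. Let $\Phi\subseteq\Gal(E/k)$ be the set of automorphisms
that induce $y\mapsto y^q$ on the residue field of $E$. Thus $|\Phi|$ is the
ramification index of $E/k$. Let $\OO$ be the ring of integers of $E_1$.

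Let $\Sigma$ be a finite set, let $U\subseteq E_1^\Sigma$ be a linear space of
functions, and put $M=U\cap\OO^\Sigma$. Both $M$ and $\OO^\Sigma/M$ are free
$\OO$-modules. For $y\in\OO^\Sigma$ define
\[
 H(y)\colon M\longrightarrow\OO^\Sigma/M,\qquad f\longmapsto yf \bmod M .
\]
This map depends $\OO$-linearly on $y$, and its rank is
\[
 \rho(y)=\dim(U+yU)-\dim U .
\]

\begin{lemma}\label{lem:local}
Let $z\colon\Sigma\to\OO_E$ be a function, and put
$\bar\rho=|\Phi|^{-1}\sum_{\tau\in\Phi}\rho(\tau\circ z)$. With respect to any
$\OO$-bases, every $R\times R$ minor of $H(z^q)$ has absolute value at most
$|\varpi|^{R-\bar\rho}$.
\end{lemma}

\begin{proof}
Write $\OO_E=\OO_k[\beta]$, which is possible by
\cite[Ch.~III, Proposition 12]{Se}. Then $z=\sum_\nu z_\nu\beta^\nu$ with
$z_\nu\in\OO_k^\Sigma$. Consider the matrix
\[
 \mathcal H(Y)=\sum_\nu H(z_\nu)Y^\nu
\]
with entries in $\OO[Y]$. For $\tau\in\Phi$ we have
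$\mathcal H(\tau\beta)=H(\tau\circ z)$, which has rank $\rho(\tau\circ z)$.
Hence an $i\times i$ minor of $\mathcal H(Y)$ vanishes at $\tau\beta$ to order
at least $(i-\rho(\tau\circ z))^+$. The $\tau\beta$ are distinct, so the minor
is divisible in $\OO[Y]$ by the monic polynomial
\[
 \prod_{\tau\in\Phi}(Y-\tau\beta)^{(i-\rho(\tau\circ z))^+}.
\]
For $\tau\in\Phi$, the element $\beta^q-\tau\beta$ lies in the maximal ideal of
$\OO_E$. So its absolute value is at most $|\varpi|^{1/|\Phi|}$. It follows
that every $i\times i$ minor of $\mathcal H(\beta^q)$ has absolute value at
most $|\varpi|^{i-\bar\rho}$. This holds for all $i\ge0$.

The $q$-th power map is an $\mathbb F_q$-algebra endomorphism of
$\OO_E/\varpi\OO_E$. Therefore
$z^q\equiv\sum_\nu z_\nu\beta^{q\nu}\pmod\varpi$, and
$H(z^q)=\mathcal H(\beta^q)+\varpi H'$ for some matrix $H'$ over $\OO$. An
$R\times R$ minor of this sum is an $\OO$-linear combination of terms
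$\varpi^{R-i}\mu$, where $0\le i\le R$ and $\mu$ is an $i\times i$ minor of
$\mathcal H(\beta^q)$. Each term has absolute value at most
$|\varpi|^{R-\bar\rho}$.
\end{proof}

\section{Interpolation determinants}\label{sec:det}

From now on we are in the setting of Theorem \ref{thm:main}. Fix $T$ such that
infinitely many $\alpha\in L$ satisfy $h(\alpha)\le T$. If there is no such
$T$, there is nothing to prove.

\subsection{The variety of conjugates}
To each such $\alpha$ attach the point
\[
 P_\alpha=(a\alpha)_{a\in A}\in\mathbb A^A\subset(\PP^1)^A .
\]
The Zariski closure of these points over $\Qb$ has an irreducible component $Z$
of dimension $n\ge1$. The set $\mathcal P$ of the points $P_\alpha$ that lie on
$Z$ is dense in $Z$. Let $x_a$ be the coordinate function with index $a$. Each
$x_a$ is injective on $\mathcal P$, hence non-constant on $Z$. Also
$h(x_a(P))\le T$ for all $P\in\mathcal P$.

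For $D=(D_a)\in\Z_{\ge0}^A$, let $W(D)$ be the space of functions on
$Z\cap\mathbb A^A$ given by polynomials over $\Qb$ of degree at most $D_a$ in
each $x_a$. Put $r(D)=\dim W(D)$ and $|D|=\sum_aD_a$. We write $\be_a$ for the
standard basis vectors of $\mathbb R^A$, and $\partial_a$ for the partial
derivatives. A polynomial is \emph{multi-affine} if it has degree at most one
in each variable.

\begin{lemma}\label{lem:hilbert}
There is an integer $d_0\ge0$ such that the following hold when all
$D_a\ge d_0$.
\begin{enumerate}[(a)]
\item The function $r(D)$ is a multi-affine polynomial of total degree $n$. Its
homogeneous part $V$ of degree $n$ has non-negative coefficients.
\item Fix $a$, and fix $D_b$ for $b\ne a$. Let $D(j)$ be the resulting vector
with $a$-th entry $j$. There are regular functions $f_1,\dots,f_\rho$ on
$Z\cap\mathbb A^A$ and integers $n_1,\dots,n_\rho\ge-d_0$ such that, for every
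$j\ge d_0$,
\[
 B_j=\{f_i\,x_a^\nu:\ 1\le i\le\rho,\ 0\le\nu<n_i+j\}
\]
is a basis of $W(D(j))$. In particular $\rho=\partial_ar(D(j))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Fujita's vanishing theorem \cite[Theorem 1.4.35]{La}. It says that if
$\mathcal F$ is a coherent sheaf on a projective variety and $\mathcal L$ is
ample, then for $d$ large the sheaf
$\mathcal F\otimes\mathcal L^{d}\otimes\mathcal N$ has no higher cohomology,
for all nef line bundles $\mathcal N$. Apply it on $(\PP^1)^A$, with
$\mathcal L=\OO(1,\dots,1)$, to $\OO_Z$ and to the ideal sheaf of $Z$. We
obtain $d_0$ such that, when all $D_a\ge d_0$,
\[
 W(D)=H^0(Z,\OO(D))\qquad\text{and}\qquad H^i(Z,\OO(D))=0\quad(i>0).
\]
Here $\OO(D)$ is trivialised over $\mathbb A^A$ in the usual way. Thus $r(D)$
is an Euler characteristic. It is a polynomial of degree $n$, with leading part
$(\sum_aD_a\mathcal L_a)^n/n!$, where $\mathcal L_a$ is the nef class
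$\OO(\be_a)|_Z$. So $V$ has non-negative coefficients. That $r$ is multi-affine
will follow from (b).

For (b), let $\pi\colon Z\to\PP^1$ be the $a$-th projection. It is surjective
and $Z$ is integral, so $\mathcal E=\pi_*\OO(D(0))$ is a torsion-free coherent
sheaf. By Grothendieck's splitting theorem,
$\mathcal E\cong\bigoplus_{i=1}^\rho\OO(n_i-1)$ for some integers $n_i$. Let
$f_i$ be the section of $\mathcal E$ over $\mathbb A^1$ given by the standard
generator of the $i$-th summand. By the projection formula,
$W(D(j))=H^0(\PP^1,\mathcal E(j))$ for $j\ge d_0$, and this space has basis
$B_j$. By the Leray spectral sequence, $H^1(\PP^1,\mathcal E(d_0))$ injects
into $H^1(Z,\OO(D(d_0)))=0$. So $n_i+d_0\ge0$ for all $i$. Hence
$r(D(j))=\sum_i(n_i+j)$ is affine in $j$.
\end{proof}

\subsection{The global bounds}\label{ss:global}
Fix an integer $d_1>d_0$. For the rest of this section, all multidegrees $D$
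satisfy $d_0\le D_a\le d_1$.

Since $\mathcal P$ is dense, there is a finite set $\Sigma\subset\mathcal P$
such that restriction to $\Sigma$ is injective on $W(d_1,\dots,d_1)$. We regard
each $W(D)$ as a space of functions on $\Sigma$. For each of the finitely many
choices of $a$ and $(D_b)_{b\ne a}$, fix functions $f_i$ as in Lemma
\ref{lem:hilbert}(b). Let $\Omega\supseteq K$ be a number field that contains
the values on $\Sigma$ of all these functions and of all the $x_a$.

For a place $v$ of $\Omega$, let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value of $\Q$. Put $d_v=[\Omega_v:\Q_v]/[\Omega:\Q]$ and
\[
 \omega_{D,v}(P)=\prod_{a\in A}\max(1,|x_a(P)|_v)^{D_a}.
\]
Let $B=(b_1,\dots,b_r)$ be a basis of $W(D)$ with values in $\Omega$. Define
\[
 \Delta_v(D,B)=\max_{P_1,\dots,P_r\in\Sigma}
 \frac{|\det(b_i(P_l))|_v}{\prod_l\omega_{D,v}(P_l)},\qquad
 \chi(D)=-\sum_vd_v\log\Delta_v(D,B).
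\]
The numbers $\Delta_v(D,B)$ are positive, and almost all are equal to $1$. By
the product formula, $\chi(D)$ does not depend on $B$.

\begin{lemma}\label{lem:global}
We have $-\log r(D)!\ \le\ \chi(D)\ \le\ T\,|D|\,r(D)$.
\end{lemma}

\begin{proof}
For a basis of monomials, $\Delta_v\le1$ at the finite places and
$\Delta_v\le r(D)!$ at the infinite places. This gives the lower bound. For the
upper bound, use at every place the same points $P_1,\dots,P_r$, chosen so that
the determinant is non-zero. By the product formula,
\[
 \chi(D)\le\sum_l\sum_vd_v\log\omega_{D,v}(P_l)
 =\sum_l\sum_aD_a\,h(x_a(P_l))\le T\,|D|\,r(D).\qedhere
\]
\end{proof}

\subsection{Convexity in one partial degree}
Fix $a\in A$, and fix $D_b$ for $b\ne a$. Use the notation of Lemma
\ref{lem:hilbert}(b), and write
\[
 x=x_a,\qquad W_j=W(D(j)),\qquad \Delta_v(j)=\Delta_v(D(j),B_j),\qquad
 \chi_v(j)=-\log\Delta_v(j).
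\]
Thus $\chi(D(j))=\sum_vd_v\chi_v(j)$. For $s\ge1$ and
$d_0+s\le j\le d_1-s$, put
\[
 \delta_s\chi_v(j)=\chi_v(j+s)-2\chi_v(j)+\chi_v(j-s).
\]

\begin{lemma}\label{lem:convex}
If $v$ is finite, then $\delta_s\chi_v(j)\ge0$. If $v$ is infinite, then
$\delta_s\chi_v(j)\ge-r(D(j))\log4$.
\end{lemma}

\begin{proof}
Put $r=r(D(j))$, so that $\dim W_{j\pm s}=r\pm s\rho$. Write $\omega_j$ for
$\omega_{D(j),v}$. Choose points $P_1,\dots,P_{r+s\rho}$ that attain
$\Delta_v(j+s)$, and points $P'_1,\dots,P'_{r-s\rho}$ that attain
$\Delta_v(j-s)$. Consider the following $2r$ linear forms on $W_j\oplus W_j$:
\[
 (f,g)\mapsto(f+x^sg)(P_l),\qquad
 (f,g)\mapsto
 \begin{cases}
  g(P'_l)&\text{if }|x(P'_l)|_v\le1,\\
  f(P'_l)&\text{otherwise.}
 \end{cases}
\]
Let $J$ be their determinant on the basis that consists of the vectors $(b,0)$
and $(0,b)$ with $b\in B_j$. Put
$\Pi=\prod_l\omega_{j+s}(P_l)\prod_l\omega_j(P'_l)$.

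For $b\in B_{j-s}$ we have $x^sb\in B_j$. So we may replace $(0,b)$ by
$(-x^sb,b)$ without changing $J$. The map $(f,g)\mapsto f+x^sg$ kills these
$r-s\rho$ vectors. Since $n_i+j\ge s$ for all $i$, it sends the other basis
vectors bijectively onto $B_{j+s}$. The matrix is now block triangular. On the
vectors $(-x^sb,b)$, the form attached to $P'_l$ is evaluation of $b$ at
$P'_l$, multiplied by a scalar of absolute value $\max(1,|x(P'_l)|_v)^s$. Hence
\[
 |J|_v=\Delta_v(j+s)\,\Delta_v(j-s)\,\Pi .
\]

On the other hand, apply Laplace expansion to the original matrix along the
vectors $(b,0)$. There are $\binom{2r}{r}\le4^r$ terms. Up to sign, each
non-zero term is a product of two evaluation determinants of $B_j$, which
between them use each of the $2r$ chosen points once, and of the factors
$x(P_l)^s$ for some of the indices $l$. So each term has absolute value at most
$\Delta_v(j)^2\,\Pi$. The lemma follows from the triangle inequality, which is
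ultrametric when $v$ is finite.
\end{proof}

For each finite place $v$ of $\Omega$, fix once and for all an extension of $v$
to $\Qb$. Suppose that $v$ lies above a prime $\p$ at which $F$ has finite
local degree. The extension gives an embedding of $\Qb$ into $\overline{K}_\p$.
Let $\varpi_v$ be a uniformiser of the local field $FK_\p$. Let
$\Phi_v\subseteq C_\p$ be the set of Frobenius elements at the induced place of
$L$. From the definitions,
\begin{equation}\label{eq:lambda}
 \sum_{v\mid\p}d_v\log|\varpi_v|_v^{-1}=\lambda_\p .
\end{equation}
If $\p\in S_a$, then $\Phi_va\subseteq A$. In that case $\Phi_v$ is finite, and
so is the inertia group of $L/F$ at $v$.

\begin{lemma}\label{lem:strict}
Let $v$ lie above $\p\in S_a$, and put $q=q_\p$. For $d_0+q\le j\le d_1-q$,
\[
 \delta_q\chi_v(j)\ \ge\
 \Bigl(q\,\partial_ar(D(j))-\frac1{|\Phi_v|}\sum_{\tau\in\Phi_v}
 \partial_{\tau a}r(D(j))\Bigr)\log|\varpi_v|_v^{-1}.
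\]
\end{lemma}

\begin{proof}
\emph{Step 1: the local fields.} Put $k=FK_\p$ and $L_v=LK_\p$. The inertia
group of $L_v/k$ is finite. So there is a finite Galois extension $E_0/k$
inside $L_v$ that contains $x(\Sigma)$ and such that $L_v/E_0$ is unramified.
Let $E$ be a finite unramified extension of $E_0$ whose residue field has more
than $|\Sigma|$ elements. Then $E/k$ is Galois. The Frobenius elements of
$L_v/k$, and those of $E/k$, restrict bijectively onto those of $E_0/k$. We may
therefore identify $\Phi_v$ with the set $\Phi$ of Section \ref{sec:local}.
Since $x(P_\alpha)=a\alpha$, we have
\begin{equation}\label{eq:conj}
 \tau\circ x=x_{\tau a}\quad\text{on }\Sigma,\qquad\tau\in\Phi .
\end{equation}
Put $E_1=E\,\Omega_v$, and let $\OO$ be its ring of integers.

\emph{Step 2: removing the weights.} By the choice of $E$, there is $c\in\OO_E$
with $|x(P)-c|_v=\max(1,|x(P)|_v)$ for all $P\in\Sigma$. The function
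$z=1/(x-c)$ then takes values in $\OO_E$. Choose
$\eta\colon\Sigma\to\Omega^\times$ with $|\eta(P)|_v=\omega_{D(0),v}(P)^{-1}$.
Then $|\eta z^j|_v=\omega_{D(j),v}^{-1}$ for every $j$.

Let $U_j\subseteq E_1^\Sigma$ be the span of $\eta z^jB_j$, and put
$M_j=U_j\cap\OO^\Sigma$. Replacing $x^\nu$ by $(x-c)^\nu=z^{-\nu}$ in $B_j$ is
a change of basis of determinant one. It turns $\eta z^jB_j$ into
\[
 B'_j=\{g_iz^\nu:\ 1\le i\le\rho,\ 0\le\nu<n_i+j\},\qquad
 g_i=\eta f_iz^{1-n_i}.
\]
The $g_i$ do not depend on $j$, so the bases $B'_j$ and the spaces $U_j$ are
nested. The number $\Delta_v(j)$ is the largest absolute value of a maximal
minor of the matrix of values of $B'_j$. Since $M_j$ is a direct summand of
$\OO^\Sigma$, this is the absolute value of the determinant of $B'_j$ with
respect to an $\OO$-basis of $M_j$.

\emph{Step 3: the second difference is a minor.} Multiplication by $z^q$
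induces a map
\[
 M_j/M_{j-q}\longrightarrow M_{j+q}/M_j
\]
between free modules of rank $q\rho$. Over $E_1$, it sends
$B'_j\setminus B'_{j-q}$ onto $B'_{j+q}\setminus B'_j$. By Step 2, its
determinant has absolute value
\[
 \frac{\Delta_v(j+q)/\Delta_v(j)}{\Delta_v(j)/\Delta_v(j-q)}
 =\exp\bigl(-\delta_q\chi_v(j)\bigr).
\]
Each of $M_{j-q}\subseteq M_j\subseteq M_{j+q}$ is a direct summand of
$\OO^\Sigma$. So, in suitable bases, this determinant is a minor of size
$q\rho$ of the map $H(z^q)$ of Section \ref{sec:local}, formed with $U=U_j$.
Lemma \ref{lem:local} gives
\[
 \delta_q\chi_v(j)\ge(q\rho-\bar\rho)\log|\varpi_v|_v^{-1}.
\]

\emph{Step 4: the ranks.} We know that $\rho=\partial_ar(D(j))$. Let
$\tau\in\Phi$ and $b=\tau a$. By \eqref{eq:conj},
$\tau\circ z=1/(x_b-\tau c)$. Multiplication by the nowhere vanishing function
$(x_b-\tau c)/(\eta z^j)$ takes $U_j+(\tau\circ z)U_j$ onto the span of
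$B_j\cup x_bB_j$. These functions are restrictions of elements of
$W(D(j)+\be_b)$. Therefore
\[
 \rho(\tau\circ z)\le r(D(j)+\be_b)-r(D(j))=\partial_br(D(j)).
\]
Averaging over $\tau$ bounds $\bar\rho$ and completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

For each $a\in A$, choose a finite subset $S'_a\subseteq S_a$ consisting of
primes with $q_\p>\kappa$. Put
\[
 \Xi=\min_{a\in A}\sum_{\p\in S'_a}\lambda_\p\frac{q_\p-\kappa}{q_\p^2}.
\]
It suffices to prove that $T\ge\theta\,\Xi/(2(1+\theta))$.

\subsection*{Step 1: a balanced multidegree}
Let $w$ maximise $V$ on the simplex
$\{w\in\mathbb R_{\ge0}^A:\ \sum_aw_a=n\}$, and put $V_0=V(w)>0$. By
homogeneity, every $y\in\mathbb R_{\ge0}^A$ satisfies
\begin{equation}\label{eq:max}
 V(w+y)\le V_0\,(1+|y|/n)^n\le V_0\,e^{|y|},\qquad |y|=\sum_ay_a .
\end{equation}
Hence $\partial_aV(w)\le V_0$ for all $a$. Euler's identity
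$\sum_aw_a\partial_aV(w)=nV_0$ then forces
\begin{equation}\label{eq:da}
 \partial_aV(w)=V_0\qquad\text{if }w_a>0 .
\end{equation}
For such $a$ we have $V(w+\theta\be_a)=(1+\theta)V_0$, because $V$ is
multi-affine. For any $b\in A$, multi-affinity and \eqref{eq:max} now give
\begin{equation}\label{eq:db}
 \partial_bV(w+\theta\be_a)
 =\frac{V(w+\theta\be_a+\theta\be_b)-V(w+\theta\be_a)}{\theta}
 \le\kappa V_0 .
\end{equation}

\subsection*{Step 2: a random perturbation}
Let $Q$ be a positive common multiple of the $q_\p$ with
$\p\in\bigcup_aS'_a$. For a large integer $m$, put
\[
 s=Qm^2,\qquad X=sm,\qquad u_a=s\lfloor mw_a\rfloor,\qquad
 t=s\lfloor m\theta\rfloor,\qquad \bar D=(d_0+u_a)_{a\in A}.
\]
As $m\to\infty$, we have $u_a/X\to w_a$, $t/X\to\theta$ and $\bar D/X\to w$.

Apply Section \ref{ss:global} with $d_1=d_0+t+\max_au_a$. The set $\Sigma$, the
field $\Omega$ and the function $\chi$ depend on $m$. The error terms below
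come only from the fixed polynomial $r$ and from the explicit bounds of Lemmas
\ref{lem:global}--\ref{lem:strict}. So they do not depend on $\Sigma$ or
$\Omega$.

Let $(\xi_a)_{a\in A}$ be independent random variables, where $\xi_a=-u_a$ with
probability $t/(t+u_a)$, and $\xi_a=t$ otherwise. Then
\[
 \EE\,\xi_a=0,\qquad \EE\,\xi_a^2=u_at .
\]
We use two elementary facts.
\begin{enumerate}[(F1)]
\item The expectation of a multi-affine polynomial in the $\xi_a$ is its value
at $0$.
\item Let $l$ be a positive divisor of $s$, and let $\phi$ be a function on
$l\Z\cap[-u_a,t]$. Suppose that $\phi(j+l)-2\phi(j)+\phi(j-l)\ge\gamma$ at all
interior points $j$, where $\gamma\in\mathbb R$. Then
\[
 \EE\,\phi(\xi_a)-\phi(0)\ge\frac{\gamma\,u_at}{2l^2}.
\]
\end{enumerate}
The first follows from independence. The second is Jensen's inequality for the
convex sequence $\phi(j)-\gamma j^2/(2l^2)$.

\subsection*{Step 3: the gain from one coordinate}
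Order the set $A$, and pass from $\bar D$ to $\bar D+\xi$ by adding one term
$\xi_a\be_a$ at a time. Consider the step with index $a$, and let
$D'=\bar D+\sum_{b<a}\xi_b\be_b$ be the multidegree before that step. We claim
that
\begin{equation}\label{eq:step}
 \EE\,\chi(D'+\xi_a\be_a)-\EE\,\chi(D')\ \ge\
 X^{n+1}\bigl(\tfrac12\theta w_aV_0\,\Xi-o(1)\bigr).
\end{equation}
If $w_a=0$, then $\xi_a=0$ and there is nothing to prove. So suppose that
$w_a>0$.

Condition on $D'$. Along the line through $D'$ in the direction $\be_a$, write
$\chi=\sum_vd_v\chi_v$ as in Section \ref{sec:det}. Let
\[
 I_v=\EE\bigl[\chi_v(\bar D_a+\xi_a)\mid D'\bigr]-\chi_v(\bar D_a).
\]
The left side of \eqref{eq:step} equals $\sum_vd_v\,\EE\,I_v$.

If $v$ is infinite, then Lemma \ref{lem:convex} and (F2) with $l=s$ give
\[
 I_v\ge-O\bigl(u_at\,s^{-2}X^n\bigr)\ge-O(m^2X^n).
\]
The weights $d_v$ of the infinite places sum to $1$, and $X=Qm^3$. So these
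places contribute at least $-o(X^{n+1})$ in total. If $v$ is finite, the same
argument gives $I_v\ge0$.

Now let $v$ lie above $\p\in S'_a$, and put $q=q_\p$. Let $D=D'+j\be_a$ with
$-u_a\le j\le t$. Then $\partial_ar(D)=\partial_ar(D')$. Since $V$ has
non-negative coefficients, we also have
\[
 \partial_br(D)\le\partial_br(D'+t\be_a)+O(X^{n-2})\qquad(b\in A).
\]
Lemma \ref{lem:strict} and (F2) with $l=q$ therefore give
\[
 I_v\ge\frac{u_at}{2q^2}
 \Bigl(q\,\partial_ar(D')-\frac1{|\Phi_v|}\sum_{\tau\in\Phi_v}
 \partial_{\tau a}r(D'+t\be_a)-O(X^{n-2})\Bigr)\log|\varpi_v|_v^{-1}.
\]
Take the expectation over $D'$. By (F1), \eqref{eq:da} and \eqref{eq:db},
\begin{align*}
 \EE\,\partial_ar(D')&=\partial_ar(\bar D)=X^{n-1}(V_0+o(1)),\\
 \EE\,\partial_br(D'+t\be_a)&=\partial_br(\bar D+t\be_a)
 \le X^{n-1}(\kappa V_0+o(1)).
\end{align*}
Using \eqref{eq:lambda}, we obtain
\[
 \sum_{v\mid\p}d_v\,\EE\,I_v\ \ge\
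 X^{n+1}\Bigl(\tfrac12\theta w_aV_0\,\lambda_\p\frac{q-\kappa}{q^2}-o(1)\Bigr).
\]
Summing over the finite set $S'_a$ proves \eqref{eq:step}.

\subsection*{Step 4: comparison with the height}
Add the inequalities \eqref{eq:step} over $a\in A$, and use $\sum_aw_a=n$. By
Lemma \ref{lem:global}, $\chi(\bar D)\ge-O(X^n\log X)$. Hence
\begin{equation}\label{eq:lower}
 \EE\,\chi(\bar D+\xi)\ \ge\
 X^{n+1}\bigl(\tfrac12\theta\,nV_0\,\Xi-o(1)\bigr).
\end{equation}
Since $r$ is multi-affine and the $\xi_a$ are independent with mean zero,
\[
 \EE\,r(\bar D+\xi)=r(\bar D),\qquad
 \EE\bigl[\xi_a\,r(\bar D+\xi)\bigr]=u_at\,\partial_ar(\bar D).
\]
The upper bound of Lemma \ref{lem:global} and Euler's identity now give
\begin{equation}\label{eq:upper}
\begin{split}
 \EE\,\chi(\bar D+\xi)
 &\le T\Bigl(|\bar D|\,r(\bar D)+\sum_au_at\,\partial_ar(\bar D)\Bigr)\\
 &=X^{n+1}\bigl(T(1+\theta)\,nV_0+o(1)\bigr).
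\end{split}
\end{equation}
Compare \eqref{eq:lower} with \eqref{eq:upper}, divide by $nV_0X^{n+1}$, and
let $m\to\infty$. We get $T(1+\theta)\ge\frac12\theta\,\Xi$, as required.
\qed

\section{Limits of the method}

The proof bounds the Northcott number explicitly. Because it passes to a
Zariski closure, it gives no bound for the degrees of the finitely many
elements of smaller height.

Theorem \ref{thm:main} uses only primes whose Frobenius elements have finitely
many conjugates. In $\Gal(\Q^{(3)}/\Q)$ these conjugacy classes are infinite,
and this is why the method does not reach that field.

For abelian extensions I do not know whether divergence of the sum in Theorem
\ref{thm:A} is needed. It is possible that finite local degree at a single
prime already implies the Northcott property.

\end{document}
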